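\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\d{\partial}
\def\ep{\varepsilon}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\sA{\mathscr A}
\def\sB{\mathscr B}
\renewcommand\div{{\rm div}\,}

\begin{document}
\title[Density patches with finite energy velocity]{H\"older regular patches of density with finite energy velocity for the two-dimensional inhomogeneous Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inhomogeneous Navier-Stokes equations; density patch; striated regularity; vacuum}

\begin{abstract}
Danchin and Zhang proved that $\cC^{1,\ep}$ patches of density persist for all time when the density jump is small and the velocity is small in a critical Besov space and has some tangential regularity. We show that, in the plane, no smallness is needed, one of the two densities may vanish, and the velocity may be any finite energy field whose momentum has a tangential derivative in $B^{\ep-1}_{2,\infty}$. This follows from a result on striated regularity for bounded densities which does not require a Lipschitz flow.

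We also describe what happens when the tangential condition is dropped. The interface always keeps a finite length, but it may instantly wind into an infinite spiral. Hence Lions' question on density patches has a negative answer for general finite energy data.
\end{abstract}
\maketitle

\section*{Introduction}
This paper deals with the \emph{inhomogeneous incompressible Navier-Stokes equations} in $\R^2$, with viscosity normalized to $1$:
\begin{equation}\tag{$INS$}
\left\{\begin{array}{l}
\d_t\rho+u\cdot\nabla\rho=0,\\
\rho(\d_tu+u\cdot\nabla u)-\Delta u+\nabla P=0,\\
\div u=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{array}\right.
\end{equation}
Global weak solutions exist for bounded $\rho_0\geq0$ and finite initial energy. {\scshape Lions} asked in \cite[p.~34]{Li} whether a drop of fluid in vacuum, or a bubble of vacuum in a fluid, keeps the regularity of its boundary. More generally, let
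\begin{equation}\label{patch}
\rho_0=\eta_1\mathbf 1_{\cD_0}+\eta_2\mathbf 1_{\cD_0^c},\qquad \eta_1,\eta_2\geq0,\quad \eta_1+\eta_2>0,
\end{equation}
with $\cD_0$ a bounded domain. If $\psi$ is the flow of $u$, the question is that of the regularity of $\cD_t:=\psi_t(\cD_0)$. It has been approached in two ways.

The first goes back to the work of {\scshape Chemin} \cite{Ch} on vortex patches. One takes a vector field $X_0$ tangent to $\d\cD_0$ and studies $X(t):=(\d_{X_0}\psi_t)\circ\psi_t^{-1}$, which solves
\begin{equation}\label{X}
\d_tX+u\cdot\nabla X=\d_Xu.
\end{equation}
In this way {\scshape Liao and Zhang} \cite{LZ1,LZ2} propagated $W^{k,p}$ regularity, $k\geq3$, for positive densities and subcritical velocities. {\scshape Danchin and Zhang} \cite{DZ} reached $\cC^{1,\ep}$ interfaces and \emph{critical} velocities, with $u_0\in\dot B^{N/p-1}_{p,1}(\R^N)$ and $\d_{X_0}u_0\in\dot B^{N/p+\ep-2}_{p,1}(\R^N)$. Their global result requires both $|\eta_1-\eta_2|$ and $u_0$ to be small.

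The second is to take $u_0$ so smooth that the whole flow is $\cC^{1,\ep}$. No smallness is then needed in the plane. {\scshape Gancedo and Garc\'ia-Ju\'arez} \cite{GG} treated positive densities and $u_0\in H^s$, $s>\ep$. Vacuum was allowed in \cite{DM,PT,H1} for $u_0\in H^1$, and in \cite{GGL} for $s>\ep$. The weakest assumption known to us is $u_0\in\dot B^0_{2,1}\cap\dot B^\ep_{2,1}$, due to {\scshape \v Skondri\'c and Violini} \cite{SV}.

For large jumps and critical velocities, only Lipschitz or $\cC^1$ regularity has been propagated, and only for $u_0$ in spaces like $\dot B^0_{2,1}$ \cite{Da,SV}. For $u_0\in L^2$, uniqueness theorems are available \cite{H2,Sk,Vi}, and {\scshape Violini} \cite{Vi} proved that $\d\cD_t$ has Hausdorff dimension one. He left open its finer structure, and in particular whether its length can become infinite.

We carry out the first approach for large finite energy data, any jump and possible vacuum. We also settle the question of the length, and show that some condition beyond finite energy is necessary for regularity.

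\section{Results}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$, and $[\,\cdot\,]_\gamma$ for the H\"older seminorm. The nonhomogeneous Besov spaces $B^s_{p,r}$ are those of \cite{BCD}, and functions in $\cC^{0,\ep}$ are bounded. We set $x^\perp:=(-x_2,x_1)$, $D_t:=\d_t+u\cdot\nabla$ and $\dot u:=D_tu$. If $\div Y=0$, then $\d_Yf$ means $\d_k(Y^kf)$. The Lie bracket
$$[Y,v]:=Y\cdot\nabla v-v\cdot\nabla Y$$
of two divergence-free fields is divergence-free. Finally, $\omega_\ell$ is a standard mollifier supported in $B(0,\ell)$.

All our densities satisfy, for some $0<\rho_*\leq\rho^*$,
\begin{equation}\label{rho}
\rho_*\mathbf 1_F\leq\rho_0\leq\rho^*\mathbf 1_F,
\end{equation}
where $F$ is either $\R^2$ or the closure of a nonempty open set with compact Lipschitz boundary. We put $F_t:=\psi_t(F)$.

We rely on the following result of {\scshape Hao, Shao, Wei and Zhang} \cite[Theorem 1.1 and Lemma 2.4]{H1}.
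\begin{thm}\label{strong}
Let $\rho_0$ satisfy \eqref{rho} and let $u_0\in H^1$ be divergence-free. Then $(INS)$ has a global solution, obtained as a limit of smooth ones, which satisfies the energy inequality and
$$\nabla u\in L^\infty(\R_+;L^2)\cap L^1_{loc}(\R_+;L^\infty),\qquad \sqrt\rho\,\dot u,\ \nabla^2u,\ \nabla P,\ \sqrt t\,\nabla\dot u\in L^2(\R_+;L^2).$$
For $2\leq p<\infty$ and $t\leq T'<\infty$, one has
\begin{equation}\label{late}
\|\sqrt{\rho(t)}\,v\|_p+\|v\|_{L^2(B(0,1))}\leq C\bigl(\|\sqrt{\rho(t)}\,v\|+\|\nabla v\|\bigr),
\end{equation}
where $C$ depends only on $p$, $T'$, $\rho_0$ and $\|\sqrt{\rho_0}\,u_0\|$.
\end{thm}
We call these solutions \emph{strong}, and treat finite energy data by approximation.
\begin{Def}
Let $u_0\in L^2$ be divergence-free. An \emph{approximating sequence} is a sequence of strong solutions $(\rho^n,u^n)$, with flows $\psi^n$ and data $(\rho_0,u_0^n)$, such that $\|\sqrt{\rho_0}(u_0^n-u_0)\|\to0$. If $u^n\to u$ in $L^2_{loc}(]0,\infty[;\cC^1_{loc})$ and $\psi^n\to\psi$ locally uniformly, we call $(\rho_0\circ\psi_t^{-1},u)$ an \emph{admissible solution}, with flow $\psi$.
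\end{Def}
By Proposition \ref{basic} below, admissible solutions exist, they are weak solutions satisfying the energy inequality, and each $\psi_t$ is a homeomorphism. If $F=\R^2$, there is only one such weak solution \cite{H2,Sk}. If $\rho_0=\mathbf 1_{\cD_0}$, an admissible solution inherits the time-weighted bounds of \cite{SV}, so it is the unique ``immediately strong'' solution of \cite{Vi}. Uniqueness plays no role in our proofs.

Here is our result on the persistence of H\"older regular patches.
\begin{thm}\label{thm:patch}
Let $\ep\in]0,1[$, let $\cD_0$ be a bounded $\cC^{1,\ep}$ domain and let $\rho_0$ be given by \eqref{patch}. Let $u_0\in L^2$ be divergence-free. Assume that
\begin{equation}\label{tan}
\d_{X_0}(\rho_0u_0)\in B^{\ep-1}_{2,\infty}
\end{equation}
for some divergence-free $X_0\in\cC^{0,\ep}$ which is tangent to $\d\cD_0$ and does not vanish on $\d\cD_0$. Then $(INS)$ has a global admissible solution such that, for all $t\geq0$, $\rho(t)=\eta_1\mathbf 1_{\cD_t}+\eta_2\mathbf 1_{\cD_t^c}$ and $\cD_t$ is a bounded $\cC^{1,\ep}$ domain.
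\end{thm}

\begin{rmk}
One may take $X_0=\nabla^\perp f_0$, where $f_0$ is a defining function of $\d\cD_0$ cut off in a small neighborhood of it. So \eqref{tan} imposes nothing away from the interface. It holds whenever, for each $\ell\leq1$, the distribution in \eqref{tan} can be written $a+\div b$ with $\ell\|a\|+\|b\|\lesssim\ell^\ep$. Here are two cases.
\begin{itemize}
\item Any $u_0\in B^\ep_{2,\infty}$: split $u_0=\omega_\ell*u_0+(u_0-\omega_\ell*u_0)$. This covers the data of \cite[Theorem 1.2]{DZ} and those of the $\cC^{1,\ep}$ results of \cite{GG,H1,SV}.
\item A shear layer $u_0=h(f_0)\nabla^\perp f_0$ along $\d\cD_0$, with an \emph{arbitrary} profile $h\in L^2(\R)$ supported near $0$: split the factor $\nabla^\perp f_0$ in the same way. In general such a field lies in no $H^s$ with $s>0$.
\end{itemize}
The index $\ep-1$ cannot be lowered, even when $\eta_1=\eta_2=1$. Indeed, let $0<\sigma<\ep$ and $u_0=\nabla^\perp(\chi|x|^\sigma)\in B^\sigma_{2,\infty}$, with $\chi$ a radial cut-off. Then $u=e^{t\Delta}u_0$. Since $\Delta\int_0^tu=u(t)-u_0$, the flow rotates each circle by an angle equal to $-|x|^\sigma/(\sigma+2)$ plus a smooth function near $0$. A smooth curve through $0$ is thus sent to a curve which is not $\cC^{1,\ep}$.
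\end{rmk}

The next statement describes the interface without \eqref{tan}.
\begin{thm}\label{thm:L2}
Let $\cD_0$ be a bounded Lipschitz domain and let $\rho_0$ be given by \eqref{patch}.

{\rm(i)} For any divergence-free $u_0\in L^2$ and any admissible solution, the length of $\d\cD_t$ is finite, locally uniformly in $t\geq0$.

{\rm(ii)} Assume that $0\in\d\cD_0$. Let $\chi\geq0$ be smooth, equal to $1$ near $0$ and to $0$ on $[1/2,\infty[$. For $\alpha>0$, set
$$u_0(x):=\alpha\,\frac{\chi(|x|)}{\log(1/|x|)}\,\frac{x^\perp}{|x|^2}\in L^2,\qquad \Lambda(r):=\frac1{4\pi}\int_{|x|>r}\frac{\rho_0|u_0|}{|x|}\,dx.$$
For any admissible solution and any $t>0$, the continuous argument of $\psi_t(y)-\psi_t(0)$ is $\Lambda(|y|)+O(1)$ as $y\to0$ along $\d\cD_0$, and $\Lambda(r)\approx\alpha\log\log(1/r)$. In particular, near $\psi_t(0)$ the curve $\d\cD_t$ is not the graph of a continuous function in any Cartesian coordinates.
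\end{thm}
Part (i) answers the question of \cite{Vi}. In part (ii), $\cD_0$ may be a disc and the energy may be arbitrarily small. A loss of regularity was expected in \cite{SV,Vi} by analogy with the heat equation. For constant density, circular flows are explicit. The point here is to handle an arbitrary jump, including vacuum.

Theorem \ref{thm:patch} is a special case of our main result.
\begin{thm}\label{thm:main}
Let $\ep\in]0,1[$ and let $\rho_0$ satisfy \eqref{rho}. Let $u_0\in L^2$ and $X_0\in\cC^{0,\ep}$ be divergence-free and satisfy \eqref{tan}. Assume that
$$\d_{X_0}\rho_0\in B^{\ep-1}_{\infty,\infty}\ \hbox{ if }F=\R^2,\qquad \d_{X_0}\rho_0\in L^\infty\ \hbox{ otherwise.}$$
Then there is a global admissible solution for which $\d_{X_0}\psi^n$ converges locally uniformly on $\R_+\times F$. The limit $\Xi=X\circ\psi$ solves \eqref{X} in the Lagrangian form $\d_t\Xi=\Xi\cdot(\nabla u)\circ\psi$ for $t>0$. Set
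$$\Phi(t,y):=\int_0^t|\nabla u(s,\psi_s(y))|\,ds.$$
For each $T'<\infty$ there is $C$ such that, for $t\leq T'$ and $y,y'\in F$,
\begin{gather}
|\Xi(t,y)-X_0(y)|\leq Ct^{\ep/2},\label{m1}\\
|\Xi(t,y)-\Xi(t,y')|\leq Ce^{\Phi(t,y)}|y-y'|^\ep,\label{m2}\\
\Phi(t,y)\leq C\bigl(1+|X_0(y)|^{-1}\bigr).\label{m3}
\end{gather}
Thus $\Xi(t)$ is $\cC^{0,\ep}$ on $F\cap\{|X_0|\geq\delta\}$ for all $\delta>0$. If $\nabla u\in L^1_{loc}(\R_+;L^\infty)$, then $X(t)\in\cC^{0,\ep}(F_t)$ locally uniformly in time.
\end{thm}
Let us compare this with \cite[Theorem 1.5]{DZ}.
\begin{itemize}
\item For $N=2$, $p\leq2$ and $\div X_0=0$, the hypotheses there imply ours and $\nabla u\in L^1(\R_+;L^\infty)$, so we recover the conclusion on $X$. Both smallness conditions and all multiplier conditions are removed.
\item Our theorem is two-dimensional and concerns finite energy data. It does not cover the cases $N\geq3$, $p>2$ or $\div X_0\neq0$ of \cite{DZ}.
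\end{itemize}

We now explain the proof. Since $\rho$ is far from constant, we cannot perturb the Stokes system, and we use energy estimates only. Up to time $\ell^2$, we replace $X$ by the smooth, time-independent field $Y_\ell:=\omega_\ell*X_0$, and we study $z:=[Y_\ell,u]$. The bracket eliminates the pressure. Moreover, $\d_{Y_\ell}\rho$ is controlled by the \emph{sup norm} of $X-Y_\ell$, so the estimates close without any H\"older norm of $X$, and hence without a Lipschitz flow.

We bound $\rho z$ in a negative norm at an earlier time $\theta^2\ell^2$. Smaller scales then enter with a factor $\theta^\ep$ and can be absorbed, much as in Campanato's iteration. Next we write $\d_{Y_\ell}u=H-D_tG$ with $G$ and $H$ H\"older continuous, and integrate along trajectories. Finally, an anisotropic interpolation shows that $\nabla u$ is integrable along each trajectory on which $X$ does not vanish.

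Section \ref{s2} deduces Theorem \ref{thm:patch} from Theorem \ref{thm:main} and proves Theorem \ref{thm:L2}. Section \ref{s3} proves Theorem \ref{thm:main}. The energy and commutator estimates are in the appendices, which do not depend on those proofs.

\section{The density patch problem}\label{s2}
We shall constantly use the following bounds, proved in Appendix \ref{sA}. Set
$$c(t):=t^{1/2}\|\nabla u\|+t\|\sqrt\rho\,\dot u\|+t^{3/2}\|\nabla\dot u\|.$$
\begin{prop}\label{basic}
Consider an approximating sequence, $2\leq p<\infty$ and $0<\gamma<1$. For every small enough $\kappa>0$ there is $T\in]0,1]$ such that all terms of the sequence satisfy, for $t\leq T$,
\begin{gather}
\sqrt t\,\|\nabla u\|+t\|\nabla^2u\|+\sqrt t\,\|u\|_{L^\infty(F_t)}+\|c\|_{L^2(0,T;dt/t)}\leq\kappa,\label{b1}\\
t\|\nabla u\|_\infty+t^{1+\gamma/2}[\nabla u]_\gamma+t^{3/2-1/p}\|(\nabla^2u,\rho\dot u)\|_p\lesssim c(t)\quad\hbox{a.e.},\label{b2}\\
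|\psi_t(y)-y|\leq\sqrt t\quad\hbox{for }y\in F,\label{b3}\\
\Bigl|\log\frac{|\psi_t(y)-\psi_t(y')|}{|y-y'|}\Bigr|\lesssim1+\Bigl(\log_+\frac t{|y-y'|^2}\Bigr)^{1/2}\quad\hbox{for }y\neq y'\hbox{ in }\R^2.\label{b4}
\end{gather}
The implicit constants do not depend on $n$ or $\kappa$. Moreover, $\nabla u^n$ is bounded in $L^2_{loc}([T,\infty[;\cC^{0,\gamma})$, and a subsequence converges to an admissible solution. Any such limit is a weak solution satisfying the energy inequality and the same bounds, and its flow consists of measure preserving homeomorphisms.
\end{prop}
By \eqref{b4}, for every $\nu>0$,
\begin{equation}\label{b5}
|\psi_t(y)-\psi_t(y')|\leq C_\nu\, r(\ell/r)^\nu\quad\hbox{if }r=|y-y'|\leq\ell\hbox{ and }t\leq\ell^2\leq T.
\end{equation}

\subsection{Persistence of H\"older regularity}
We prove Theorem \ref{thm:patch}, assuming Theorem \ref{thm:main}. Take $F={\rm Supp}\,\rho_0$, which contains $\d\cD_0$. As $X_0$ is tangent to $\d\cD_0$, we have $\d_{X_0}\rho_0=0$, and Theorem \ref{thm:main} applies.

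Parametrize a component of $\d\cD_0$ by $\Gamma$, with $\Gamma'=(X_0/|X_0|)\circ\Gamma$. Passing to the limit in the chain rule for $\psi^n_t\circ\Gamma$ gives
$$(\psi_t\circ\Gamma)'=\Xi(t,\Gamma)/|X_0(\Gamma)|.$$
Since $|X_0|$ is bounded below on $\d\cD_0$, this derivative is $\cC^{0,\ep}$ by \eqref{m2} and \eqref{m3}. It does not vanish, because $|\Xi|\geq e^{-\Phi}|X_0|$. As $\psi_t$ is a homeomorphism of $\R^2$, the domain $\cD_t$ is of class $\cC^{1,\ep}$.\qed

\subsection{The length of the interface}
We prove Theorem \ref{thm:L2} (i). Length is lower semicontinuous, and the flow starting from time $T$ is Lipschitz. It is thus enough to bound $\int_{\d\cD_0}e^{\Phi(T,y)}d\mathcal H^1(y)$ uniformly along the approximating sequence.

By \eqref{b3} and Morrey's inequality, for $y\in\d\cD_0$,
$$|\nabla u(t,\psi_t(y))|^4\lesssim\int_{B(y,\sqrt t)}\bigl(t^{-1}|\nabla u|^4+t|\nabla^2u|^4\bigr)dx.$$
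A disc of radius $\sqrt t$ meets $\d\cD_0$ in a set of length $O(\sqrt t)$. Integrating in $y$ and using \eqref{b2}, we get $\|(\nabla u)\circ\psi_t\|_{L^4(\d\cD_0)}\lesssim t^{1/8}c(t)/t$. Hence, for $r^2\leq T$,
$$\|\Phi(r^2,\cdot)\|_{L^4(\d\cD_0)}^4\lesssim r,\qquad \Phi(T,y)-\Phi(r^2,y)\lesssim\int_{r^2}^Tc\,\frac{dt}t\lesssim\sqrt{\log(1/r)}.$$
With $r=e^{-s^2}$ and $s$ large, this gives $\mathcal H^1(\{y\in\d\cD_0:\Phi(T,y)>1+Cs\})\lesssim e^{-s^2}$. The required bound follows.\qed

\subsection{Formation of a spiral}
We prove Theorem \ref{thm:L2} (ii). Write $u_0=g(|x|)x^\perp/|x|^2$, so that $g$ is bounded and belongs to $L^2(dr/r)$. The size of $\Lambda$ follows from the fact that $\rho_0\geq\rho_*$ on a sector with vertex $0$. Let $x(t):=\psi_t(0)\in F_t$ and $\mathcal L:=L^\infty(0,T)\cap L^2(0,T;dt/t)$.

\subsubsection*{First step: a square function}
We claim that
$$m(t):=\sqrt t\,\|\nabla u\|+t^{1/4}\|\rho u\|_4+\sqrt t\,\|u\|_{L^\infty(F_t)}\quad\hbox{belongs to }\mathcal L.$$
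It is bounded by \eqref{b1} and the energy inequality. Integration along trajectories and \eqref{b2} give
$$\|\rho u(t)\|_4\leq\|\rho u(T)\|_4+C\int_t^Ts^{-5/4}c(s)\,ds,$$
so the second term of $m$ is in $L^2(dt/t)$ by Hardy's inequality. Each point of $F_t$ is within distance $C\sqrt t$ of a disc of radius $\sqrt t$ contained in $F_t$ (see Appendix \ref{sA}). Averaging over that disc bounds the third term by $C(t^{1/4}\|\rho u\|_4+t\|\nabla u\|_\infty)$. This proves the claim.

\subsubsection*{Second step: the velocity gradient at $x(t)$}
Write $u=\nabla^\perp\phi$ and $\Sigma(t):=\nabla^2\phi(t,x(t))$. Let $E$ be the fundamental solution $|x|^2\log|x|/(8\pi)$ of $\Delta^2$, smoothly cut off outside the unit disc. The fields $k_{ij}:=\nabla^\perp\d_i\d_jE$ are divergence-free and compactly supported, with $|k|\lesssim|x|^{-1}$ and $|\nabla k|\lesssim|x|^{-2}$. In the unit disc,
$$4\pi k_{ij}=\delta_{ij}\,x^\perp/|x|^2+\nabla^\perp(x_ix_j/|x|^2).$$
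The last field is radial, hence orthogonal to $u_0$. Therefore, whatever $\rho_0$ is,
\begin{equation}\label{iso}
\int_{|x|>r}\rho_0u_0\cdot k_{ij}\,dx=\Lambda(r)\,\delta_{ij}.
\end{equation}
Consider the matrix $\Theta(t):=\langle\rho u,k(\cdot-x(t))\rangle$. For $t>0$, differentiation along the flow yields
$$\Theta'=\langle\rho\dot u,k(\cdot-x(t))\rangle+O\Bigl(\int\rho|u|\,\frac{|u(t,x)-u(t,x(t))|}{|x-x(t)|^2}\,dx\Bigr).$$
The first term equals $\langle\Delta u,k(\cdot-x(t))\rangle=-\Sigma+O(\|\nabla u\|)$, since $\Delta^2E-\delta_0\in\cC_c^\infty$. Splitting the last integral at $|x-x(t)|=\sqrt t$ bounds it by
$$C\|u\|_{L^\infty(F_t)}\bigl(\sqrt t\,\|\nabla u\|_\infty+t^{-1/4}\|\rho u\|_4\bigr)\lesssim m(c+m)/t.$$
Hence
\begin{equation}\label{Sigma}
\Sigma+\Theta'\in L^1(0,T).
\end{equation}

We now compare $\Theta$ with \eqref{iso}. Let $\ell=\sqrt t$ and $k^\ell:=\omega_\ell*k$. As $|x(t)|\leq\ell$,
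$$\|k(\cdot-x(t))-k^\ell\|_{4/3}\lesssim\ell^{1/2},\quad\|\nabla k^\ell\|\lesssim\ell^{-1},\quad|k^\ell-k\mathbf 1_{|x|>\ell}|\lesssim\ell^{-1}(1+|x|/\ell)^{-2}.$$
Test the momentum equation on $[0,t]$ against $k^\ell$, and use $\|\nabla u\|+\|\rho u\otimes u\|\lesssim m(s)/\sqrt s$ at time $s$. We find that $R(t):=\Theta(t)-\Lambda(\sqrt t)\,{\rm Id}$ satisfies
$$|R(t)|\lesssim m(t)+\int_0^1m(ts)\frac{ds}{\sqrt s}+\int_0^\infty\frac{g(s\sqrt t)}{(1+s)^2}\,ds.$$
By Minkowski's inequality, $R\in\mathcal L$.

\subsubsection*{Third step: rotation of the chords}
Let $y$ run through a short arc of $\d\cD_0$ ending at $0$, and set $r:=|y|$. Write $w:=\psi_t(y)-x(t)=|w|e$, where $e=(\cos\vartheta,\sin\vartheta)$, $\vartheta$ is continuous in $(t,y)$ and $\vartheta(0,\cdot)$ is bounded.

For $t\leq r^2$, we have $|w|\approx r$ by \eqref{b4}. Thus $|\d_t\vartheta|\lesssim r^{-1/2}\|\nabla u\|_4\lesssim r^{-1/2}t^{-3/4}$, and $\vartheta(r^2,y)=O(1)$.

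For $r^2\leq t\leq T$, Inequalities \eqref{b2} and \eqref{b5} give
$$|\d_t\vartheta|\lesssim c/t,\qquad|\d_t\vartheta-\Sigma e\cdot e|\lesssim[\nabla u]_\gamma|w|^\gamma\lesssim(r/\sqrt t)^{\gamma/2}c/t.$$
Using \eqref{Sigma} and integrating by parts, we obtain
$$\vartheta(T,y)=\Lambda(r)-\int_{r^2}^TR'e\cdot e\,dt+O(1)=\Lambda(r)+O\Bigl(1+\int_0^T|R|\,c\,\frac{dt}t\Bigr)=\Lambda(r)+O(1).$$
The same holds at any time $t>0$, because $\|\nabla u\|_\infty$ is integrable between $t$ and $T$. Chords of a graph are never vertical, so their arguments stay bounded. This proves the last assertion.\qed

\section{The proof of persistence of striated regularity}\label{s3}
Fix $\gamma\in]\ep,1[$ and $q:=2/(1-\gamma)$. Let $d:={\rm dist}(\cdot,F)$. For $0<\ell\leq\ell_0$, with $\ell_0\leq1$ depending only on $F$, set
$$F_\ell^-:=\{{\rm dist}(\cdot,F^c)>\ell\},\quad F_\ell^+:=\{d\leq\ell\},\quad\|v\|_{(\ell)}:=\|\nabla v\|+\ell^{-1}\|v\|_{L^2(F_\ell^-)}.$$
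If $F=\R^2$, then $F_\ell^\pm=\R^2$. In Appendix \ref{sA} we show that
\begin{equation}\label{sob}
\ell^{-2/p}\|v\|_{L^p(F_\ell^+)}+\Bigl\|\frac v{\ell+d}\Bigr\|_{L^2(\{d\leq2\})}\leq C_p\|v\|_{(\ell)},\qquad2\leq p<\infty.
\end{equation}
We also show there that one may take $T\leq\ell_0^2$ in Proposition \ref{basic}, and that for $t\leq\ell^2\leq T$,
\begin{equation}\label{incl}
F_\ell^-\subset F_t\subset F_\ell^+,\quad\hbox{whence}\quad\|v\|_{(\ell)}\approx\|\nabla v\|+\ell^{-1}\|\sqrt{\rho(t)}\,v\|.
\end{equation}
At $t=0$ this holds for all $\ell\leq\ell_0$.

Let $V$ be the Hilbert space of divergence-free $v\in H^1_{loc}$ with $\nabla v$ and $\sqrt{\rho_0}\,v$ in $L^2$. Let $V^2:=\{v\in V:\nabla^2v\in L^2\}$. Smooth compactly supported divergence-free fields are dense in $V$ (cut off the stream function, logarithmically if $F$ is bounded). Elements of $V$ may therefore be used as test functions.

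The hypotheses and conclusions of Theorem \ref{thm:main} involve only the values of $X_0$ on $F$. Outside $F$, we replace the stream function of $X_0$ by the Whitney extension of its $1$-jet \cite[Chap.~VI]{St}, suitably cut off. We may thus assume that $X_0=0$ for $d\geq1$, and $|\nabla^kX_0|\lesssim d^{\ep-k}$ on $F^c$ for $k=1,2$. Then $Y_\ell:=\omega_\ell*X_0$ is divergence-free and
\begin{equation}\label{Y}
\|Y_\ell-X_0\|_\infty\lesssim\ell^\ep,\qquad|\nabla^kY_\ell|\lesssim(\ell+d)^{\ep-k}\mathbf 1_{d\leq2}\quad(k=1,2).
\end{equation}
Together with \eqref{sob}, this gives
\begin{equation}\label{vY}
\|v\cdot\nabla Y_\ell\|_{(\ell)}\lesssim\ell^{\ep-1}\|v\|_{(\ell)}.
\end{equation}
In particular, $[Y_\ell,\cdot\,]$ maps $V^2$ to $V$.

In Subsections \ref{s31} and \ref{s32}, $(\rho,u)$ is a term of an approximating sequence whose initial velocities satisfy, with a common constant $K$,
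\begin{equation}\label{T}
|\langle\rho_0u_0^n,[Y_\ell,\varphi]\rangle|\leq K\ell^\ep\bigl(\|\varphi\|_{(\ell)}+\ell\|\nabla^2\varphi\|\bigr)\quad\hbox{for }\ell\leq\ell_0,\ \varphi\in V^2.
\end{equation}
Such a sequence is built in Subsection \ref{s33}. Implicit constants may depend on $K$, but not on $n$, $\ell$, $\kappa$ or the parameter $\theta$ below.

Let $T$ correspond to $\kappa$ in Proposition \ref{basic}. Set $I_\ell:=[\ell^2/4,\ell^2]$, $\Xi:=\d_{X_0}\psi=X\circ\psi$ and
\begin{align*}
\sA&:=\sup_{\ell^2\leq T}\ell^{1-\ep}\Bigl(\sup_{I_\ell}\|\sqrt\rho\,\d_{Y_\ell}u\|+\|\nabla\d_{Y_\ell}u\|_{L^2(I_\ell;L^2)}\Bigr),\\
\sB&:=\sup_{t\leq T}t^{-\ep/2}\|\Xi(t)-X_0\|_{L^\infty(F)},\qquad M:=1+\sA+\sB.
\end{align*}
These quantities are finite for a strong solution. For $\sA$ this is clear from Theorem \ref{strong}. For $\sB$, that theorem and \eqref{b2} give $\int_0^t\|\nabla u\|_\infty ds=O(\sqrt t)$. Our first goal is to bound $M$ independently of $n$.

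\subsection{Bounds involving the density}\label{s31}
\begin{lemma}\label{dens}
Let $t\leq\ell^2\leq T$, or $t=0$ and $\ell\leq\ell_0$. Set $\beta(t):=\ell^\ep+Mt^{\ep/2}$. Then
\begin{equation}\label{ab}
\d_{Y_\ell}\rho(t)=a+\div b,\qquad\ell\|a\|_\infty+\|b\|_\infty\lesssim\beta(t),
\end{equation}
where $a$ and $b$ vanish outside $F_t$. Consequently, for all vector fields $v$ and $\varphi$,
\begin{equation}\label{mass}
|\langle\rho v,[Y_\ell,\varphi]\rangle+\langle\rho[Y_\ell,v],\varphi\rangle|\lesssim\beta(t)\,\ell\,\|v\|_{(\ell)}\|\varphi\|_{(\ell)}.
\end{equation}
\end{lemma}
\begin{proof}
Write $\d_{Y_\ell}\rho=\mu+\div(\rho(Y_\ell-X))$ with $\mu:=\div(\rho X)$. By \eqref{b3} and \eqref{Y},
\begin{equation}\label{XY}
\|X-Y_\ell\|_{L^\infty(F_t)}\lesssim\beta(t).
\end{equation}
A change of variables gives $\langle\mu,h\rangle=\langle\d_{X_0}\rho_0,h\circ\psi_t\rangle$. This proves \eqref{ab} if $\d_{X_0}\rho_0$ is bounded.

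If $F=\R^2$, we use duality and the finite difference norm of $B^{1-\ep}_{1,1}$:
$$|\langle\mu,h\rangle|\lesssim\|h\|_1+\int_{|y|\leq1}\|h\circ\psi_t(\cdot+y)-h\circ\psi_t\|_1\,\frac{dy}{|y|^{3-\ep}}.$$
The region $|y|\geq\ell$ contributes $O(\ell^{\ep-1}\|h\|_1)$. For $|y|\leq\ell$, \eqref{b5} gives $|\psi_t(\cdot+y)-\psi_t|\leq\delta:=C|y|(\ell/|y|)^{\ep/2}$. Now $\|h-\omega_\delta*h\|_1\leq\delta\|\nabla h\|_1$, and
$$|\omega_\delta*h(x)-\omega_\delta*h(x')|\lesssim\delta^{-1}\int_{B(x,2\delta)}|\nabla h|\quad\hbox{if }|x-x'|\leq\delta.$$
As $\psi_t$ preserves measure, the $L^1$ norm under the integral is $O(\delta\|\nabla h\|_1)$. Thus $|\langle\mu,h\rangle|\lesssim\ell^\ep(\ell^{-1}\|h\|_1+\|\nabla h\|_1)$, and \eqref{ab} follows from the Hahn-Banach theorem.

The expression in \eqref{mass} equals $-\langle\d_{Y_\ell}\rho,v\cdot\varphi\rangle+O(\ell^{\ep-1}\|\sqrt\rho\,v\|\|\sqrt\rho\,\varphi\|)$. We conclude by \eqref{ab} and \eqref{incl}.
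\end{proof}

\subsection{Estimates for the striated regularity}\label{s32}
Let $\kappa\leq\theta\leq1/4$. Fix $\ell$ with $\ell^2\leq T$ and write
$$\lambda:=\theta\ell,\qquad Y:=Y_\ell,\qquad\zeta:=\d_Yu,\qquad z:=[Y,u]=\zeta-u\cdot\nabla Y.$$
Denote by $\|\cdot\|_*$ the norm dual to $\|\cdot\|_{(\ell)}$ on $V$. Since $\zeta=\d_{Y_{\sqrt t}}u+(Y-Y_{\sqrt t})\cdot\nabla u$, the definition of $\sA$, \eqref{b1}, \eqref{Y} and the energy inequality give
\begin{equation}\label{z}
\|\sqrt\rho\,\zeta\|+\|\sqrt\rho\,z\|\lesssim\beta(t)\,t^{-1/2}\quad\hbox{for }t\leq\ell^2.
\end{equation}

\subsubsection*{First step: a weak bound at time $\lambda^2$}
We claim that
\begin{equation}\label{step1}
\|(\rho z)(\lambda^2)\|_*\lesssim\ell^\ep(\theta^{-1}+\theta^\ep M).
\end{equation}
Let $\beta_1:=\beta(\lambda^2)=\ell^\ep(1+\theta^\ep M)$. Take $\varphi\in V$ with $\|\varphi\|_{(\ell)}=1$ and set $\varphi_1:=\omega_\lambda*\varphi$. Then
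$$\|\varphi-\varphi_1\|\lesssim\lambda,\qquad\|\varphi_1\|_{(\ell)}\lesssim1,\qquad\|\nabla\varphi_1\|_\infty+\|\nabla^2\varphi_1\|\lesssim\lambda^{-1}.$$
Testing the momentum equation against $[Y,\varphi_1]$ gives
\begin{equation}\label{weak}
\langle(\rho u)(\lambda^2),[Y,\varphi_1]\rangle=\langle\rho_0u_0^n,[Y,\varphi_1]\rangle+\int_0^{\lambda^2}\langle\rho u\otimes u-\nabla u,\nabla[Y,\varphi_1]\rangle\,dt.
\end{equation}
By \eqref{T}, the initial term is $O(\ell^\ep/\theta)$.

For the viscous term, apply \eqref{c2} on each interval $I_r$ with $r=2^{-j}\lambda$, $j\geq0$. Since $\int_{I_r}\|\nabla\d_{Y_r}u\|\,dt\leq\sA r^\ep$, this term is bounded by
$$C\sA\lambda^\ep+C\ell^{\ep-1}\theta^{-1}\int_0^{\lambda^2}t^{-1/2}dt\lesssim\beta_1.$$

For the convection term, note that $\|\nabla[Y,\varphi_1]-\d_Y\nabla\varphi_1\|\lesssim\ell^{\ep-1}$ by \eqref{Y} and \eqref{vY}, and that $\|\rho u\otimes u\|\lesssim t^{-1/2}$. We may thus replace $\nabla[Y,\varphi_1]$ by $\d_Y\nabla\varphi_1$, with an error $O(\ell^\ep)$. Setting $h:=(u\otimes u):\nabla\varphi_1$, we have
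$$\langle\rho u\otimes u,\d_Y\nabla\varphi_1\rangle=-\langle\d_Y\rho,h\rangle-\langle\rho(\zeta\otimes u+u\otimes\zeta),\nabla\varphi_1\rangle.$$
Furthermore,
$$\int_{F_t}\Bigl(|\nabla h|+\frac{|h|}\ell\Bigr)\lesssim\|\sqrt\rho\,u\|\|\nabla u\|\|\nabla\varphi_1\|_\infty+\|\rho u\otimes u\|\Bigl(\|\nabla^2\varphi_1\|+\frac1\ell\Bigr)\lesssim\frac1{\lambda\sqrt t}.$$
By \eqref{ab} and \eqref{z}, both terms in the preceding identity are $O(\beta_1\lambda^{-1}t^{-1/2})$. Their time integral is $O(\beta_1)$. So the left-hand side of \eqref{weak} is $O(\beta_1+\ell^\ep/\theta)$.

At time $\lambda^2$ we have $\ell\|u\|_{(\ell)}\lesssim1+\kappa/\theta\lesssim1$. Hence \eqref{mass} gives the same bound for $\langle\rho z,\varphi_1\rangle$. Finally, $|\langle\rho z,\varphi-\varphi_1\rangle|\lesssim\beta_1$ by \eqref{z}. This proves \eqref{step1}.

\subsubsection*{Second step: bounds for $\sA$}
For $t>0$, the fields $\zeta$ and $z$ are locally $H^1$ in space-time, and
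\begin{equation}\label{Dz}
D_t\zeta=\d_Y\dot u-z\cdot\nabla u,\qquad D_tz=[Y,\dot u]-z\cdot\nabla u-u^iu^j\d_i\d_jY.
\end{equation}
Define $f(t)\in V'$ by
$$\langle f,\varphi\rangle:=\langle\rho D_tz,\varphi\rangle+\langle\nabla z,\nabla\varphi\rangle.$$
For $\varphi\in V^2$, add to this the identity $\langle\rho\dot u,[Y,\varphi]\rangle+\langle\nabla u,\nabla[Y,\varphi]\rangle=0$. By \eqref{Dz}, \eqref{mass} and \eqref{c1}, we get on $[\lambda^2,\ell^2]$
\begin{align*}
\|f\|_*&\lesssim M\ell^{1+\ep}\|\dot u\|_{(\ell)}+\ell^{\ep-1}\|u\|_{(\ell)}+\ell\|\nabla u\|_\infty\|\sqrt\rho\,z\|+\ell^{\ep-1}\|\rho u\otimes u\|\\
&\leq C_\theta\,\ell^{\ep-2}(1+Mc(t)).
\end{align*}
Set $\langle\tilde f,\varphi\rangle:=\langle f,\varphi\rangle+\langle\rho z,u\cdot\nabla\varphi\rangle$. By \eqref{b1} and \eqref{z}, $\|\tilde f-f\|_*\leq C_\theta\kappa M\ell^{\ep-2}$. With
$$\cE:=\theta^\ep M+C_\theta(1+\kappa M)$$
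and $C_\theta$ large enough, we therefore have
\begin{equation}\label{f}
\|(\rho z)(\lambda^2)\|_*+\ell\Bigl(\int_{\lambda^2}^{\ell^2}\bigl(\|f\|_*^2+\|\tilde f\|_*^2\bigr)dt\Bigr)^{1/2}\lesssim\cE\ell^\ep.
\end{equation}

Let $Z(t):=\int_{\lambda^2}^tz\,ds$. Integrating $\frac d{dt}\langle\rho z,\varphi\rangle+\langle\nabla z,\nabla\varphi\rangle=\langle\tilde f,\varphi\rangle$ gives
$$\langle(\rho z)(t),\varphi\rangle+\langle\nabla Z(t),\nabla\varphi\rangle=\Bigl\langle(\rho z)(\lambda^2)+\int_{\lambda^2}^t\tilde f\,ds,\varphi\Bigr\rangle.$$
Take $\varphi=z(t)=Z'(t)$, integrate in time, and integrate by parts on the right. By \eqref{f},
$$Q^2:=\int_{\lambda^2}^{\ell^2}\|\sqrt\rho\,z\|^2dt+\sup_t\|\nabla Z\|^2\lesssim\cE\ell^\ep\sup_t\|Z\|_{(\ell)}.$$
Since $\rho\geq\rho_*$ on $F_\ell^-$ during the whole interval, $\|Z\|_{(\ell)}\lesssim Q$. Hence $Q\lesssim\cE\ell^\ep$, with a constant independent of $\theta$.

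In particular, $\|\sqrt\rho\,z\|\lesssim\cE\ell^{\ep-1}$ at some time in $[\ell^2/8,\ell^2/4]$. Taking $\varphi=z$ in the definition of $f$ gives
$$\frac d{dt}\|\sqrt\rho\,z\|^2+\|\nabla z\|^2\lesssim\|f\|_*^2+\ell^{-2}\|\sqrt\rho\,z\|^2.$$
Integrating from that time, we get $\sup_{I_\ell}\|\sqrt\rho\,z\|+\|\nabla z\|_{L^2(I_\ell;L^2)}\lesssim\cE\ell^{\ep-1}$. By \eqref{vY}, $\|\zeta-z\|_{(\ell)}\lesssim\ell^{\ep-2}$ on $I_\ell$, so $\zeta$ obeys the same bound. Taking the supremum over $\ell$,
\begin{equation}\label{A}
\sA\lesssim\theta^\ep M+C_\theta(1+\kappa M).
\end{equation}

\subsubsection*{Third step: bounds for $\sB$}
Let $\mathbb P$ be the Leray projector, and let $\chi_0\in\cC_c^\infty$ be radial and equal to $1$ near $0$. Set
$$J:=\chi_0(\ell D),\qquad S:=({\rm Id}-J)(-\Delta)^{-1}\mathbb P,\qquad|g|_\ell:=\|g\|_{L^\infty(F_\ell^+)}+\ell^\gamma[g]_\gamma.$$
The momentum equation gives $u=Ju-S(\rho\dot u)$. By \eqref{Dz},
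$$\d_Y(\rho\dot u)=\dot u\,\d_Y\rho+\rho z\cdot\nabla u+D_t(\rho\zeta).$$
Applying $\d_Y$ to the formula for $u$, we obtain
\begin{equation}\label{GH}
\zeta=H-D_tG,\qquad G:=S(\rho\zeta),
\end{equation}
where
$$H:=J\zeta+[\d_Y,J]u-[\d_Y,S](\rho\dot u)+[\d_u,S](\rho\zeta)-S(\rho z\cdot\nabla u)-S(\dot u\,\d_Y\rho).$$
On $I_\ell$, by \eqref{b2}, \eqref{sob} and \eqref{incl}, we have
$$\ell\|\nabla u\|+\ell^2\|\nabla u\|_\infty+\ell^3\|\dot u\|_{(\ell)}\lesssim c,\qquad\|v\|_{L^q(F_t)}\lesssim\ell^{1-\gamma}\|v\|_{(\ell)}.$$
By \eqref{ab}, $\dot u\,\d_Y\rho=a\dot u-b\cdot\nabla\dot u+\d_k(b^k\dot u)$. Lemma \ref{kernel} and \eqref{z} now bound the six terms of $H$ in the norm $|\cdot|_\ell$, up to a constant, by
$$\|\zeta\|_{(\ell)},\quad\ell^{\ep-2}c,\quad\ell^{\ep-2}c,\quad c\,\|\zeta\|_{(\ell)},\quad M\ell^{\ep-2}c,\quad M\ell^{\ep-2}c$$
respectively. In $L^2(I_\ell)$, the norm of $c$ is at most $\kappa\ell$ and that of $\|\zeta\|_{(\ell)}$ is $O(\sA\ell^{\ep-1})$. Also $|G|_\ell\lesssim\ell\|\rho\zeta\|$. Therefore
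\begin{equation}\label{GHb}
\sup_{I_\ell}|G|_\ell+\int_{I_\ell}|H|_\ell\,dt\lesssim(\sA+\kappa M)\ell^\ep.
\end{equation}
All the fields in \eqref{GH} are continuous in $x$, so that identity may be integrated along every trajectory. It gives, on $I_\ell$,
\begin{equation}\label{ode}
\d_t(\Xi+G\circ\psi)=\bigl((X-Y)\cdot\nabla u+H\bigr)\circ\psi.
\end{equation}
By \eqref{XY}, \eqref{GHb} and $\int_{I_\ell}\|\nabla u\|_\infty dt\lesssim\kappa$, the oscillation of $\Xi(\cdot,y)$ on $I_\ell$ is $O((\sA+\kappa M)\ell^\ep)$ for $y\in F$. Summing over $\ell=2^{-j}\sqrt t$ gives $\sB\lesssim\sA+\kappa M$. With \eqref{A}, we arrive at
$$M\leq C\theta^\ep M+C'_\theta(1+\kappa M).$$
Choose $\theta$ with $C\theta^\ep\leq1/4$, and then $\kappa\leq\theta$ with $C'_\theta\kappa\leq1/4$. This fixes $T$ independently of $n$. As $M$ is finite, we conclude that $M\lesssim1$. This proves \eqref{m1} on $[0,T]$.

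\subsubsection*{Fourth step: the H\"older estimate}
Let $y,y'\in F$ and $r:=|y-y'|$. Set $x:=\psi_t(y)$, $x':=\psi_t(y')$ and $\delta(t):=\Xi(t,y)-\Xi(t,y')$. For $t\leq\min(r^2,T)$, \eqref{m1} gives $|\delta(t)|\lesssim r^\ep$. On $I_\ell$ with $\ell\geq r$, \eqref{ode} gives
\begin{multline*}
\frac d{dt}\bigl(\delta+G(x)-G(x')\bigr)=\delta\cdot\nabla u(x)+\bigl(Y(x')-Y(x)\bigr)\cdot\nabla u(x)\\
+(X-Y)(x')\cdot\bigl(\nabla u(x)-\nabla u(x')\bigr)+H(x)-H(x').
\end{multline*}
Fix $\gamma'\in]\ep,\gamma[$. By \eqref{b5}, $(|x-x'|/\ell)^\gamma\lesssim(r/\ell)^{\gamma'}$. Hence, by \eqref{b2}, \eqref{Y}, \eqref{XY} and \eqref{GHb}, the difference $G(x)-G(x')$ is $O(\ell^\ep(r/\ell)^{\gamma'})$. So is the integral over $I_\ell$ of each term on the right except the first.

Since $\gamma'>\ep$, the sum of these errors over $\ell=2^{-j}\sqrt t\geq r$ is $O(r^\ep)$. The interval $[r^2/4,r^2]$ contributes $O(r^\ep)$ to the integral of the first term. Gronwall's lemma gives
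\begin{equation}\label{hold}
|\delta(t)|\lesssim r^\ep\exp\Bigl(\int_{\min(t,r^2)}^t|\nabla u(s,\psi_s(y))|\,ds\Bigr),\qquad t\leq T.
\end{equation}

\subsubsection*{Fifth step: integrability of $\nabla u$ along trajectories}
Let $y\in F$ with $e:=X_0(y)\neq0$. For $t\in I_\ell$, set $x:=\psi_t(y)$, $g:=\nabla u$ and $L:=\ell^{1/(1+\ep)}\geq\ell$. We have $|Y-e|\lesssim L^\ep$ on $B(x,2L)$. Since $\sA\lesssim1$,
$$\int_{I_\ell}\|\d_eg\|_{L^2(B(x,2L))}dt\lesssim\int_{I_\ell}\bigl(\|\nabla\zeta\|+\ell^{\ep-1}\|\nabla u\|+L^\ep\|\nabla^2u\|\bigr)dt\lesssim L^\ep.$$
The one-dimensional Sobolev inequality on segments of length $2L$ parallel to $e$ gives
$$\|g\|_{L^2(B(x,\ell))}\lesssim(\ell/L)^{1/2}\bigl(\|g\|+L|e|^{-1}\|\d_eg\|_{L^2(B(x,2L))}\bigr).$$
As $L^{1+\ep}=\ell$ and $\ell/L\leq\ell^{\ep/2}$, it follows that
$$\int_{I_\ell}\|g\|_{L^2(B(x,\ell))}dt\lesssim(1+|e|^{-1})\,\ell^{1+\ep/4}.$$
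For $\tau\leq1$, we have $|g(x)|\lesssim(\tau\ell)^{-1}\|g\|_{L^2(B(x,\ell))}+(\tau\ell)^\gamma[g]_\gamma$. Taking $\tau=\ell^{\ep/8}$ and using \eqref{b2}, we obtain
$$\int_{I_\ell}|\nabla u(t,\psi_t(y))|\,dt\lesssim(1+|e|^{-1})\,\ell^{\gamma\ep/8}.$$
Summing over $\ell=2^{-j}\sqrt T$ proves \eqref{m3} on $[0,T]$.

\subsection{The regularization process}\label{s33}
It remains to construct an approximating sequence satisfying \eqref{T}. Since \eqref{tan} bears on the momentum, we regularize by a resolvent adapted to $\rho_0$ rather than by convolution.

We first restate \eqref{tan}. For $\varphi\in V$, the field $\tilde\varphi:=(1-d/\ell)_+\varphi$ equals $\varphi$ on $F$. By \eqref{sob},
$$|\langle\rho_0u_0,\d_{X_0}\varphi\rangle|\lesssim\|\tilde\varphi\|_{B^{1-\ep}_{2,1}}\lesssim\|\tilde\varphi\|^\ep\|\tilde\varphi\|_{H^1}^{1-\ep}\lesssim\ell^\ep\|\varphi\|_{(\ell)}.$$
With \eqref{Y}, this yields
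\begin{equation}\label{T0}
|\langle\rho_0u_0,[Y_\ell,\varphi]\rangle|\lesssim\ell^\ep\|\varphi\|_{(\ell)}\quad\hbox{for }\ell\leq\ell_0.
\end{equation}

For $r\leq\ell_0$, let $v=v_r$ minimize $\|\sqrt{\rho_0}(v-u_0)\|^2+r^2\|\nabla v\|^2$ over $V$. Then
\begin{equation}\label{res}
\langle\rho_0v,\varphi\rangle+r^2\langle\nabla v,\nabla\varphi\rangle=\langle\rho_0u_0,\varphi\rangle\quad\hbox{for }\varphi\in V.
\end{equation}
By minimality, $\|\sqrt{\rho_0}\,v\|+r\|\nabla v\|\lesssim1$, and $\sqrt{\rho_0}(v_r-u_0)\to0$ in $L^2$ as $r\to0$. By the regularity of the Stokes system, $v\in V^2$.

Let $z:=[Y_r,v]\in V$. Test \eqref{res} against $[Y_r,\varphi]$, $\varphi\in V^2$. Using \eqref{mass} at $t=0$, \eqref{c1} and \eqref{T0}, we find
$$|\langle\rho_0z,\varphi\rangle+r^2\langle\nabla z,\nabla\varphi\rangle|\lesssim r^\ep\|\varphi\|_{(r)}.$$
By density we may take $\varphi=z$. This gives $\|z\|_{(r)}\lesssim r^{\ep-2}$ and, by \eqref{vY},
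\begin{equation}\label{vr}
\|\d_{Y_r}v\|_{(r)}\lesssim r^{\ep-2}.
\end{equation}
We can now check \eqref{T} for $v$, uniformly in $r$.
\begin{itemize}
\item If $\ell\geq r$, then \eqref{res}, \eqref{c2} and \eqref{vr} give
$$|\langle\rho_0(u_0-v),[Y_\ell,\varphi]\rangle|\lesssim(r^\ep+r\ell^{\ep-1})\bigl(\|\varphi\|_{(\ell)}+\ell\|\nabla^2\varphi\|\bigr),$$
and we conclude by \eqref{T0}.
\item If $\ell\leq r$, then $\ell\|v\|_{(\ell)}\lesssim1$. By \eqref{vr} and \eqref{Y},
$$\|\sqrt{\rho_0}\,[Y_\ell,v]\|\lesssim r^{\ep-1}+r^\ep\|\nabla v\|+\ell^{\ep-1}\lesssim\ell^{\ep-1},$$
and we conclude by \eqref{mass} at $t=0$.
\end{itemize}
If $F$ is unbounded, then $v\in H^1$. Otherwise we cut off its stream function outside a disc containing $F$, which leaves $\rho_0v$ unchanged. Taking $r=\ell_0/n$ defines the required $u_0^n$.

Extract a subsequence converging to an admissible solution. By \eqref{b1} and \eqref{b2}, the exponential in \eqref{hold} is at most $\exp(C\sqrt{\log_+(1/|y-y'|)})$. Together with \eqref{m1} and the equation for $\d_t\Xi^n$, this shows that $(\Xi^n)$ is equicontinuous on $[0,T]\times F$. Along a further subsequence we pass to the limit in that equation, in \eqref{m1} and in \eqref{hold}. Fatou's lemma gives \eqref{m3}.

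For $t\geq T$, we have $\Xi^n(t,y)=D\psi^n_{t,T}(\psi^n_T(y))\,\Xi^n(T,y)$, where $\psi^n_{t,T}$ is the flow from $T$ to $t$. By Proposition \ref{basic}, $D\psi^n_{t,T}$ is bounded in $\cC^{0,\gamma}$ for $t\leq T'$. By \eqref{b4}, $\psi^n_T$ is uniformly H\"older of exponent $\ep/\gamma$ at distances at most $1$. The convergence and \eqref{m1}--\eqref{m3} therefore extend to $[0,T']$.

Finally, if $\nabla u\in L^1_{loc}(\R_+;L^\infty)$, then $\Phi$ is bounded and $\psi_t$ is bi-Lipschitz. This gives the last assertion of Theorem \ref{thm:main}.\qed

\appendix
\section{Estimates at the energy level}\label{sA}
The ingredients of this appendix are known. The energy inequalities come from \cite{LSZ,H1}. The $\sqrt t$ bound on the displacement and the Sobolev inequality at scale $\sqrt t$ were introduced for patches in \cite{SV}, and distortion bounds like \eqref{b4} are used in \cite{H2,Vi}. We give proofs because we need smallness for short times, uniformly in $n$.

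\begin{proof}[Proof of \eqref{sob}]
Since $\d F$ is compact and Lipschitz, for $\ell\leq\ell_0$ each point of $F_\ell^+$ is within distance $C\ell$ of a disc of radius $\ell$ contained in $F_\ell^-$. Cover $F_\ell^+$, with bounded overlap, by discs of radius $C'\ell$ each containing such a small disc. Applying the Poincar\'e-Sobolev inequality on each of them and summing bounds the first term.

The function $w:=\min(1,d/\ell)\,v$ vanishes on $F$. Hardy's inequality in $F^c$ gives $\|w/d\|_{L^2(\{0<d\leq2\})}\lesssim\|\nabla w\|\lesssim\|v\|_{(\ell)}$, which bounds the second term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{basic} and \eqref{incl}]
By \cite[Lemma 3.2]{LSZ} and \cite[Section 3.1]{H1}, smooth solutions satisfy
$$\frac d{dt}\|\nabla u\|^2+\|\sqrt\rho\,\dot u\|^2\leq C\|\nabla u\|^4,\qquad\Psi'+\frac12\|\nabla\dot u\|^2\leq C\|\nabla u\|^2\|\sqrt\rho\,\dot u\|^2.$$
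Here $C$ depends only on an upper bound for the density, and the functional $\Psi:=\frac12\|\sqrt\rho\,\dot u\|^2-\int P\,\d_iu^j\d_ju^i$ obeys
$$\tfrac14\|\sqrt\rho\,\dot u\|^2-C\|\nabla u\|^4\leq\Psi\leq\|\sqrt\rho\,\dot u\|^2+C\|\nabla u\|^4.$$
Multiply the two differential inequalities by $t$ and $t^2$ respectively. Gronwall's lemma and the energy identity give
$$\mathcal N(T)^2:=\sup_{t\leq T}\bigl(t\|\nabla u\|^2+t^2\|\sqrt\rho\,\dot u\|^2\bigr)+\int_0^Tc^2\,\frac{dt}t\lesssim\int_0^T\|\nabla u\|^2dt.$$
Let $\varphi\in\cC_c^\infty$ be divergence-free and $T\leq1$. By the energy identity and the weak form of the two equations,
\begin{align*}
2\int_0^T\|\nabla u\|^2dt&\leq\|\sqrt{\rho_0}\,u(0)\|^2-2\langle(\rho u)(T),\varphi\rangle+\int\rho(T)|\varphi|^2\\
&\leq\|\sqrt{\rho_0}(u(0)-\varphi)\|^2+C_\varphi\sqrt T.
\end{align*}
The resulting bound for $\mathcal N(T)$ passes to strong solutions by lower semicontinuity. As $(\sqrt{\rho_0}\,u_0^n)$ is relatively compact in $L^2$, $\mathcal N(T)\to0$ as $T\to0$, uniformly in $n$. Since $\Delta u=\mathbb P(\rho\dot u)$, this gives \eqref{b1} except for its third term. It also gives $\|\nabla u\|_4\lesssim\mathcal N(T)t^{-3/4}$.

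Suppose that $|\psi_s(y)-y|\leq\sqrt s$ for $y\in\d F$ and $s\leq t$. This is true for small $t$, because a strong solution belongs to $L^2(0,1;L^\infty_{loc})$. Then $\d F_s$ never meets a point at distance more than $\sqrt t$ from $\d F$, so \eqref{incl} holds at time $t$ for all $\ell\in[\sqrt t,\ell_0]$. Comparing $u$ with its average on a disc of radius $\ell$ in $F_\ell^-$, we get
$$\|u\|_{L^\infty(F_t)}\lesssim\ell^{-1}\|\sqrt\rho\,u\|+\ell^{1/2}\|\nabla u\|_4\lesssim\ell^{-1}+\ell^{1/2}t^{-3/4}\mathcal N(T).$$
Take $\ell=L\sqrt t$ with $L$ large, and then $T$ small. The right-hand side is at most $\kappa/(4\sqrt t)$, so $|\psi_t(y)-y|\leq\kappa\sqrt t/2$ on $F$. A continuity argument proves \eqref{b1}, \eqref{b3} and \eqref{incl} on $[0,T]$.

By \eqref{sob} and \eqref{incl},
$$\|\nabla^2u\|_p\lesssim\|\rho\dot u\|_p\lesssim t^{1/p}\|\dot u\|_{(\sqrt t)}\lesssim t^{1/p-3/2}c.$$
Morrey's inequality and $\|\nabla u\|_\infty\lesssim t^{-1/2}\|\nabla u\|+t^{\gamma/2}[\nabla u]_\gamma$ complete the proof of \eqref{b2}.

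Let $h(t):=|\psi_t(y)-\psi_t(y')|$ and $r:=h(0)$. We have $|h'|\lesssim\|\nabla u\|_4h^{1/2}\lesssim\kappa t^{-3/4}h^{1/2}$. For small $\kappa$, this gives $r/2\leq h\leq2r$ when $t\leq r^2$. For larger $t$, \eqref{b4} follows from $\int_{r^2}^t\|\nabla u\|_\infty ds\lesssim\sqrt{\log(t/r^2)}$.

For $t\geq T$, we use \eqref{late} in place of \eqref{sob}, together with the boundedness of $\mathcal N$. This bounds $\nabla u^n$ in $L^2_{loc}([T,\infty[;W^{1,p})$ for all $p\in[2,\infty[$, and hence in $L^2_{loc}([T,\infty[;\cC^{0,\gamma})$.

On compact subsets of $]0,\infty[\times\R^2$, $u^n$ is thus bounded in $L^2_tW^{2,p}_x$ and $\d_tu^n$ is bounded in $L^2$. The Aubin-Lions lemma gives a convergent subsequence. Near $t=0$ we have $|u^n|\lesssim t^{-3/4}(1+d)^{1/2}$. With \eqref{b4}, this makes the flows and their inverses locally equicontinuous. Their limits are measure preserving homeomorphisms, and $\rho^n\to\rho_0\circ\psi_t^{-1}$ in $L^1_{loc}$.

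We may now pass to the limit in the weak formulation, the energy bound controlling small times. The energy inequality, \eqref{b1}, \eqref{b3}, \eqref{b4} and \eqref{incl} pass to the limit, and \eqref{b2} follows from them as above.
\end{proof}

\section{Commutator estimates}
\begin{lemma}
For $v,\varphi\in V^2$ and $r\leq\ell\leq\ell_0$,
\begin{gather}
|\langle\nabla v,\nabla[Y_\ell,\varphi]\rangle+\langle\nabla[Y_\ell,v],\nabla\varphi\rangle|\lesssim\ell^{\ep-1}\|v\|_{(\ell)}\|\varphi\|_{(\ell)},\label{c1}\\
|\langle\nabla v,\nabla[Y_\ell,\varphi]\rangle|\lesssim\|\nabla\d_{Y_r}v\|\|\nabla\varphi\|+\ell^{\ep-1}\|\nabla v\|\bigl(\|\varphi\|_{(\ell)}+\ell\|\nabla^2\varphi\|\bigr).\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
The operator $\d_{Y_\ell}$ is skew-symmetric. So \eqref{Y} and \eqref{vY} give
$$\langle\nabla v,\nabla[Y_\ell,\varphi]\rangle=-\langle\nabla\d_{Y_\ell}v,\nabla\varphi\rangle+O\bigl(\ell^{\ep-1}\|\nabla v\|\|\varphi\|_{(\ell)}\bigr).$$
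Applying \eqref{vY} to $v$ gives \eqref{c1}. For \eqref{c2}, write
$$\langle\nabla\d_{Y_\ell}v,\nabla\varphi\rangle=\langle\nabla\d_{Y_r}v,\nabla\varphi\rangle-\langle(Y_\ell-Y_r)\cdot\nabla v,\Delta\varphi\rangle$$
and use $\|Y_\ell-Y_r\|_\infty\lesssim\ell^\ep$.
\end{proof}

\begin{lemma}\label{kernel}
Let $J$, $S$ and $|\cdot|_\ell$ be as in Subsection \ref{s32}, and let $W$ be a Lipschitz divergence-free field. Then
\begin{gather*}
|Jg|_\ell\lesssim\|g\|_{(\ell)},\qquad|Sg|_\ell\lesssim\ell\|g\|,\qquad|S\d_kg|_\ell\lesssim\ell^\gamma\|g\|_q,\\
|[\d_W,J]g|_\ell\lesssim\|\nabla W\|_\infty\|\nabla g\|,\qquad|[\d_W,S]g|_\ell\lesssim\ell^{1+\gamma}\|\nabla W\|_\infty\|g\|_q.
\end{gather*}
\end{lemma}
\begin{proof}
Bernstein's inequality gives $[Jg]_\gamma\lesssim\|\nabla Jg\|_q\lesssim\ell^{-\gamma}\|\nabla g\|$. Also $\|Jg-g\|\lesssim\ell\|\nabla g\|$. Comparing $Jg$ with its average on a disc of radius $\ell$ in $F_\ell^-$ gives the first bound.

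The other bounds hold with the sup norm taken over $\R^2$, so we may rescale to $\ell=1$. By Mikhlin's theorem, $S$ maps $L^2$ to $H^2$ and $S\d_k$ maps $L^q$ to $W^{1,q}$. Both spaces embed in $\cC^{0,\gamma}$.

Let $\mathcal J$ and $\mathcal S$ be the kernels of $J$ and $S$. The first is a Schwartz function. The symbol of $S$ is smooth of order $-2$, so $|\nabla^j\mathcal S(x)|\lesssim|x|^{-j}(1+|x|)^{-4}$ for $j=1,2$. We have
\begin{align*}
[\d_W,J]g(x)&=\int\mathcal J(x-x')\,(W(x)-W(x'))\cdot\nabla g(x')\,dx',\\
[\d_W,S]g(x)&=\int(W(x)-W(x'))\cdot\nabla\mathcal S(x-x')\,g(x')\,dx'.
\end{align*}
These kernels and their $x$-gradients have norm $O(\|\nabla W\|_\infty)$, in $L^2(dx')$ for the first and in $L^{q'}(dx')$ for the second, since $q'<2$. H\"older's inequality bounds both commutators in $W^{1,\infty}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
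\bibitem{Ch} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 26 (1993).
\bibitem{Da} R. Danchin, Global well-posedness for two-dimensional inhomogeneous viscous flows with rough data via dynamic interpolation, \emph{Anal. PDE} 18 (2025), 1231--1270.
\bibitem{DM} R. Danchin and P. B. Mucha, The incompressible Navier-Stokes equations in vacuum, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{DZ} R. Danchin and X. Zhang, On the persistence of H\"older regular patches of density for the inhomogeneous Navier-Stokes equations, \emph{J. \'Ec. polytech. Math.} 4 (2017), 781--811. Theorem numbers refer to arXiv:1612.00282.
\bibitem{GG} F. Gancedo and E. Garc\'ia-Ju\'arez, Global regularity of 2D density patches for inhomogeneous Navier-Stokes, arXiv:1612.08665.
\bibitem{GGL} F. Gancedo, E. Garc\'ia-Ju\'arez and P. Luna-Velasco, On 2D Navier-Stokes free boundary: nonnegative density and small viscosity contrast, arXiv:2507.09333.
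\bibitem{H1} T. Hao, F. Shao, D. Wei and Z. Zhang, On the density patch problem for the 2-D inhomogeneous Navier-Stokes equations, arXiv:2406.07984.
\bibitem{H2} T. Hao, F. Shao, D. Wei and Z. Zhang, Global well-posedness of inhomogeneous Navier-Stokes equations with bounded density, arXiv:2406.19907.
\bibitem{LZ1} X. Liao and P. Zhang, On the global regularity of 2-D density patch for inhomogeneous incompressible viscous flow, arXiv:1503.04898.
\bibitem{LZ2} X. Liao and P. Zhang, Global regularities of two-dimensional density patch for inhomogeneous incompressible viscous flow with general density, arXiv:1604.07922.
\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.
\bibitem{LSZ} B. L\"u, X. Shi and X. Zhong, Global existence and large time asymptotic behavior of strong solutions to the Cauchy problem of 2D density-dependent Navier-Stokes equations with vacuum, \emph{Nonlinearity} 31 (2018).
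\bibitem{PT} C. Prange and J. Tan, Free boundary regularity of vacuum states for incompressible viscous flows in unbounded domains, preprint, 2023.
\bibitem{Sk} S. \v Skondri\'c, Inhomogeneous 2D Navier-Stokes equations: existence, uniqueness, stability, continuity in time and energy conservation of weak solutions, arXiv:2504.16638.
\bibitem{SV} S. \v Skondri\'c and A. Violini, On Lions' density patch problem at a critical level of regularity, arXiv:2604.16017.
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{Vi} A. Violini, $L^2(\R^2)$ well-posedness and logarithmic Lipschitz regularity for the density patch problem, arXiv:2607.10676.
\end{thebibliography}
\end{document}
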